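\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}\newcommand{\A}{\mathbb A}
\newcommand{\cK}{\mathcal K}\newcommand{\cQ}{\mathcal Q}\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}\newcommand{\cC}{\mathcal C}\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}\newcommand{\cE}{\mathcal E}
\newcommand{\Id}{\mathrm{Id}}\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ba}{\mathbf a}\newcommand{\bb}{\mathbf b}
\newcommand{\step}[1]{\medskip\noindent{\bf #1.}\ }
\newtheorem{Main}{Theorem}\renewcommand{\theMain}{\Alph{Main}}
\newtheorem*{Cor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}\newtheorem{defin}[lemma]{Definition}
\numberwithin{equation}{section}

\title{Densely attracted by an elliptic fixed point}
\author{Claude}
\date{Autonomous unpublished manuscript}
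\begin{document}

\begin{abstract}
We construct nearly integrable symplectic diffeomorphisms of $\R^6$ which have a dense orbit, and a dense set of orbits homoclinic to an elliptic fixed point of arbitrary frequency. Moreover, any two invariant tori in a family of almost full measure are joined by a dense set of heteroclinic orbits. The same holds in higher dimensions and on $\T^n\times\R^n$, $n\ge3$.
\end{abstract}
\maketitle

\section{Introduction}

A fixed point of a symplectic diffeomorphism of $\R^{2n}$ is elliptic when the derivative there is conjugate to a product of $n$ plane rotations. Their rotation numbers form the frequency vector $\omega$, which is non-resonant if $1,\omega_1,\dots,\omega_n$ are rationally independent. The basin of a fixed point, or of an invariant torus, is the set of points whose forward orbit converges to it. It has measure zero, by Poincar\'e recurrence.

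Lyapunov unstable non-resonant fixed points were constructed in the smooth category by Anosov and Katok \cite{AK} and, with a non-degenerate Birkhoff normal form, by Douady \cite{D}. For analytic Hamiltonians see \cite{F,FPSS}, and for resonant points see \cite{KMV}. Fayad, Marco and Sauzin \cite{FMS} found a Gevrey diffeomorphism of $\R^6$ with a non-resonant elliptic fixed point whose basin contains another orbit. In their example the frequency is produced by the construction, and the map is infinitely tangent to a rotation.

The same authors point to a related problem, that of orbits whose limit sets are large and contain families of invariant tori. Its strongest form is the quasi-ergodic hypothesis, which predicts a dense orbit on a typical energy surface. Herman \cite{H} asked for a single example close to the integrable Hamiltonian $|r|^2/2$. Near convex integrable systems, orbits have been found whose closure has maximal Hausdorff dimension \cite{KS}, positive measure \cite{KZZ}, or almost full measure \cite{GK}, as well as orbits asymptotic to a KAM torus \cite{ZC}. None of these orbits is shown to be dense. The transitive examples of \cite{FS} are perturbations of linear systems, which have no twist.

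We treat both problems at once, for maps, starting in the dimension of \cite{FMS}. Let $\A$ be either the plane with the action $a(z)=|z|^2/2$, or the cylinder $\T\times\R$ with the action $a(\theta,r)=r$. Given arbitrary smooth functions $h_1,\dots,h_n$, let $\tau_j$ be the time-one map of $h_j\circ a$, and set
\[
X=\A^n,\qquad T_0=\tau_1\times\dots\times\tau_n .
\]
For $\ba=(a_1,\dots,a_n)$, the torus $\cT_\ba=\{a(z_j)=a_j \text{ for all } j\}$ is invariant under $T_0$. When $\A=\R^2$, the torus $\cT_0$ is the origin. Below, $C^k$ norms are uniform over $X$.

\begin{Main}\label{main}
Let $n\ge3$ and let $\cK$ be a closed nowhere dense subset of $a(\A)$. For all $k\in\mathbb N$ and $\varepsilon>0$ there is a $C^\infty$ symplectic diffeomorphism $\Psi$ of $X$, with $\|\Psi-\Id\|_{C^k}<\varepsilon$ and $C^\infty$-tangent to $\Id$ along every torus $\cT_\ba$ with $\ba\in\cK^n$, such that $T=T_0\circ\Psi$ has the following properties.
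\begin{itemize}
\item[(i)] $T$ has a dense orbit in $X$.
\item[(ii)] For all $\ba,\bb\in\cK^n$, the points $z$ such that
\[
\lim_{m\to-\infty}\dist(T^mz,\cT_\ba)=0=\lim_{m\to+\infty}\dist(T^mz,\cT_\bb)
\]
are dense in $X$.
\end{itemize}
\end{Main}

The complement of $\cK$ may have arbitrarily small measure. Thus $T$ can have uncountably many invariant Lagrangian tori which fill almost all the volume of a given bounded region, and each of which has a dense basin. For $T_0(\theta,r)=(\theta+r,r)$, item (i) answers the discrete-time form of Herman's question for all $n\geq3$. Taking $\A=\R^2$ and $0\in\cK$ gives the following.

\begin{Cor}
For $n\ge3$ and any $\omega\in\R^n$, there is a transitive smooth symplectic diffeomorphism of $\R^{2n}$ for which the origin is an elliptic fixed point of frequency $\omega$, and the orbits homoclinic to the origin are dense. Its Birkhoff normal form can be any series $\sum_jh_j(a_j)$ compatible with $\omega$, degenerate or not.
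\end{Cor}

With a non-degenerate twist the conclusions fail for $n=1$, because of invariant circles. We do not settle the case $n=2$: the construction needs an Anosov flow inside two of the factors while it travels along a third. We also make no claim about Gevrey or analytic regularity, or about generic perturbations.

Several ideas are borrowed. Letting the factors drive one another in turn is the scheme of \cite{FMS}, which descends from the synchronization method of Herman, Marco and Sauzin (see \cite{MS}). Section~\ref{mech} combines homoclinic excursions with recurrence, as in \cite{Br,Mo,GLS}; see \cite{NP,P} for large transitive sets obtained in this spirit. Open dense chaotic sets whose complement consists of tori appear in \cite{HPT,CHPZ}, outside the setting of twist maps. Our Anosov flow comes from Givental's Lagrangian surfaces \cite{Gi}; Anosov hypersurfaces are also studied in \cite{Be}. The main work here is to build a connected, open and dense partially hyperbolic set arbitrarily close to $T_0$.

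\section{Preliminaries and outline of the strategy}

Hamiltonian vector fields are defined by $\iota_{X_f}\omega=df$. If $\A=\R^2$ we may assume $0\in\cK$. We fix a countable set $\cQ$ of action values, disjoint from $\cK$, such that $\cK\cup\cQ$ is closed and nowhere dense, and $\cQ$ accumulates on the infinite ends of $a(\A)$ and on every point of $\cK$ from each available side.

\begin{defin}
A diffeomorphism, or a family of commuting flows, is \emph{tame} if every compact set lies in a compact invariant set on which the derivatives grow subexponentially with time, in both directions.

A \emph{periodic disc} of a surface map $F$ is an open set $D$, symplectically identified with a round disc centred at $0$, such that for some $m$ the sets $D,\dots,F^{m-1}(D)$ are disjoint and $F^m=\Id$ on $D$. Coordinates on the iterates of $D$ are transported by $F$.
\end{defin}

\begin{lemma}\label{discs}
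For $j=1,2,3$ there is a tame area-preserving map $F_j=\tau_j\circ\varphi_j$, with $\varphi_j$ arbitrarily close to $\Id$ and $C^\infty$-tangent to $\Id$ where $a\in\cK\cup\cQ$, which has an invariant family of pairwise disjoint periodic discs with dense union. These discs avoid the set $\{a\in\cK\cup\cQ\}$.
\end{lemma}

The proof is in Appendix~\ref{app}. From now on a periodic disc is a member of these families. We put
\[
F=F_1\times F_2\times F_3,\qquad T_1=F\times\tau_4\times\dots\times\tau_n .
\]
A \emph{block} is a product of three periodic discs in $\A^3$. Blocks are pairwise disjoint and have dense union. They are permuted by $F$, and the return map to each block is the identity.

\begin{lemma}\label{surface}
There are a closed hyperbolic surface $\Sigma$ having closed geodesics of lengths $1$ and $\sqrt2$, a number $b>0$, and a symplectic embedding $e$ of $\{\zeta\in T^*\Sigma:|\zeta|<b\}$ onto a dense subset of the open unit ball of $\R^4$.
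\end{lemma}

\begin{proof}
By \cite{Gi}, every closed non-orientable surface whose Euler characteristic is a negative multiple of $4$ has a Lagrangian embedding in $\R^4$. Let $\Sigma$ be the connected sum of two tori and a Klein bottle. Give it a hyperbolic metric in which the curves cutting off the two tori are geodesics of lengths $1$ and $\sqrt2$. Weinstein's neighbourhood theorem \cite{W} and a rescaling give a symplectic embedding $e_1$ of some $\{|\zeta|\le b\}$ in the open unit ball.

Let $b_m\uparrow b$, and let $(O_m)$ be a basis of open sets of the ball. Suppose that $O_m$ misses $C=e_m(\{|\zeta|\le b_m\})$. A component of the complement of $C$ which meets $O_m$ accumulates on $C$, so it contains a point of $e_m(\{|\zeta|<b_{m+1}\})$. Move this point into $O_m$ by a Hamiltonian diffeomorphism compactly supported in that component, and compose it with $e_m$ to get $e_{m+1}$. If $O_m$ meets $C$, put $e_{m+1}=e_m$. The sequence is eventually constant on each compact subset of $\{|\zeta|<b\}$, and its limit is $e$.
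\end{proof}

Let $M$ be the unit cotangent bundle of $\Sigma$, with contact form $\alpha$, Reeb field $R$ and geodesic flow $g_t$. We write nonzero covectors as $\zeta=I\xi$ with $I>0$ and $\xi\in M$, so that the Liouville form is $I\alpha$.

Fix closed orbits $\gamma_0,\dots,\gamma_r$ of $g_t$ whose classes generate $H_1(\Sigma,\mathbb Z)$, and which include the geodesics of lengths $1$ and $\sqrt2$ with both orientations. Fix points $o_i\in\gamma_i$. If $\alpha_0$ is the radial primitive of the symplectic form of $\R^4$, then
\[
e^*\alpha_0=I\alpha+\beta+du
\]
for some function $u$ and some closed $1$-form $\beta$ pulled back from $\Sigma$. We choose $\beta$ to vanish near each $o_i$.

The next lemma allows the size of $e$ to vary with a parameter.

\begin{lemma}\label{scale}
Let $(S,\omega_S)$ be a symplectic surface, and $\kappa>0$ a function on $S$ with a complete Hamiltonian flow $\chi$. The map
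\[
\cE(\zeta,c)=\Big(\sqrt{\kappa(c)}\;e\big(\zeta/\kappa(c)\big),\ \chi_{u(\zeta/\kappa(c))}(c)\Big)
\]
embeds $\{|\zeta|<b\kappa(c)\}$ onto an open dense subset of $\{(z,c)\in\R^4\times S:|z|^2<\kappa(c)\}$. It pulls back the product symplectic form to $d(I\alpha+\kappa\beta)+\omega_S$.
\end{lemma}

\begin{proof}
Since $\chi$ preserves $\kappa$, the map $\cE$ is a diffeomorphism onto the set where $z/\sqrt{\kappa(c)}$ lies in the image of $e$. Put $\tilde u=u(\zeta/\kappa)$. As $\alpha_0$ vanishes on radial vectors, the first component pulls $\alpha_0$ back to $I\alpha+\kappa\beta+\kappa\,d\tilde u$. The second pulls $\omega_S$ back to $\omega_S+d\tilde u\wedge d\kappa$. The terms in $\tilde u$ cancel.
\end{proof}

The proof of Theorem~\ref{main} goes as follows.
\begin{itemize}
\item Two periodic discs and the whole third factor form a set $D\times D'\times\A$ which crosses all the invariant circles of that factor. We place thin tubes in such sets and join them inside blocks, until their union is dense.
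\item A small Hamiltonian commuting with $F$ moves each cross-section of the tubes along the geodesic flow. This motion is very slow, but it dominates the remaining directions, which are tame.
\item A last perturbation, supported near finitely many homoclinic geodesics, lets orbits travel along the tubes. It preserves an unstable and a stable cone field, so that no open set is left out.
\end{itemize}
We begin with the last point.

\section{The transport mechanism}\label{mech}

Let $(Y,\omega_Y)$ be a connected symplectic manifold with a complete Riemannian metric. Let $\rho>0$ and $\kappa$ be Poisson commuting functions on $Y$ whose flows $\psi$ and $\chi$ are complete and form a tame family. In this section, an \emph{invariant} subset of $Y$ is one preserved by both flows. By tameness and Poincar\'e's theorem, each map $\psi_s\chi_h$ has a dense set of recurrent points.

For a function $P$ on $M\times Y$ with $|P|<\rho$, consider the $2$-form
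\[
\omega_P=d\big((\rho+P)\alpha+\kappa\beta\big)+\omega_Y .
\]
Its kernel is spanned by the vector field $R+U+V$, where $U\in\ker\alpha\subset TM$ and $V\in TY$ are determined by
\begin{equation}\label{field}
\begin{aligned}
\iota_V\omega_Y&=d_Y(\rho+P)+\beta(R+U)\,d\kappa,\\
(\rho+P)\,\iota_Ud\alpha&=\big(d_MP-d\kappa(V)\,\beta\big)\big|_{\ker\alpha}.
\end{aligned}
\end{equation}
(The first equation determines $d\kappa(V)$, then the second gives $U$.) We denote its flow by $\Phi_t$. For $P=0$ this flow is
\begin{equation}\label{free}
(\xi,y)\mapsto\big(g_t\xi,\ \Gamma(\xi,t)y\big),\qquad
\Gamma(\xi,t)=\psi_t\circ\chi_{\int_0^t\beta(R)(g_s\xi)\,ds}.
\end{equation}

A \emph{nest} is a pair of decreasing sequences $(Y_k)$, $(Z_k)$ of nonempty invariant open sets, with $Y_k$ connected and $\dist(Y_k,Y\smallsetminus Z_k)>1$. An orbit \emph{follows} the nest in the future if, for each $k$, it lies in $M\times\overline{Z_k}$ at all large times. Following a nest in the past is defined likewise.

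\begin{prop}\label{transport}
There is a locally finite sequence of compactly supported functions $P_m$ on $M\times Y$ with the following property. If $\varepsilon_1,\varepsilon_2,\ldots>0$ are chosen successively small enough, and $P=\sum\varepsilon_mP_m$, then $\Phi$ is complete and has a dense forward orbit. Moreover, for any two nests, the orbits which follow the first in the past and the second in the future are dense.
\end{prop}

\begin{proof}
There are five steps.

\step1 \emph{Geodesics.} Write $v=v^0+v^++v^-$ for the Anosov splitting of $TM$, with a metric in which $Dg_t$ multiplies the lengths of the components by $1$, $e^t$, $e^{-t}$.

The weak stable leaf of $\gamma_0$ is dense, so it crosses every unstable horocyclic arc of length $1$, transversally and at an interior point. By compactness, finitely many compact discs of this leaf suffice to cross all these arcs, and all nearby curves. Let $\Delta^s$ be the closure of the forward orbit of these discs. It is a compact, nowhere dense, forward invariant subset of the leaf. For some $\delta>0$, it meets every regular curve whose velocity $v$ satisfies
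\[
|v^0|+|v^-|\le\delta|v^+|,\qquad \int|v^+|\ge1 .
\]
Define $\Delta^u$ in the same way for reversed time, with the same $\delta$.

For $1\le i\le r$ choose a heteroclinic geodesic from $\gamma_0$ to $\gamma_i$ and another from $\gamma_i$ to $\gamma_0$. Call them \emph{free}. Together with $\Delta^s$, $\Delta^u$ and the $\gamma_i$, they form a compact nowhere dense set $\Lambda$.

Fix an immersion $(f_1,\dots,f_N):Y\to\R^N$ and put $f_0=1$. Points homoclinic to $\gamma_0$ are dense in $M$. We can therefore choose distinct homoclinic geodesics $\eta_\nu$, indexed by $\nu=(i,\lambda)\in\{0,\dots,N\}\times\{1,-\sqrt2\}$, each with a marked point outside $\Lambda$ near which $\beta=0$. Surround the marked points by small disjoint closed flow boxes on which $\beta=0$. Each box misses $\Lambda$ and the other $\eta_\nu$, and meets its own geodesic in one segment. Outside the boxes we shall have $P=0$.

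Let $W_i^u$ and $W_i^s$ be open unstable and stable horocyclic arcs centred at $o_i$. We take them much shorter than the distance from $\gamma_i$ to the boxes, and inside a ball on which $\beta=0$. Each of the chosen geodesics $\eta$, going from $\gamma_i$ to $\gamma_j$, is parametrized so that $\eta(0)\in W^u_i$ and $\eta(L)\in W^s_j$ for some $L>0$.

\step2 \emph{The perturbation.} Let $(\theta_m)$ be a locally finite partition of unity on $Y$ with compact supports, and put
\[
q_i=f_i\sum_m\varepsilon_m\theta_m\qquad(0\le i\le N).
\]
Since $q_0>0$, the vector fields $X_{q_i}$ span $TY$ everywhere.

In the box of $\eta_\nu$, extend the parameter of $\eta_\nu$ to a function $t(\xi)$ with $dt=\alpha$ along $\eta_\nu$. Take $b_\nu\ge0$ supported in the box, depending only on $t(\xi)$ near $\eta_\nu$, and with integral $1$ along $\eta_\nu$. On this box set
\[
P(\xi,y)=\lambda\,b_\nu(\xi)\;q_i\big(\Gamma(\eta_\nu(0),t(\xi))^{-1}y\big),\qquad \nu=(i,\lambda).
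\]
This has the form $\sum\varepsilon_mP_m$ required in the statement. By \eqref{field}, $U=0$ over $\eta_\nu$. Writing $\phi^i$ for the flow of $q_i$, we obtain
\begin{equation}\label{kick}
\Phi_t(\eta_\nu(0),y)=\big(\eta_\nu(t),\ \Gamma(\eta_\nu(0),t)\,\phi^i_{\lambda s(t)}(y)\big),
\end{equation}
where $s(t)$ increases from $0$ to $1$ on $[0,L]$.

\step3 \emph{Cones.} For a tangent vector $(v,w)$ at $(\xi,y)$ put $\tilde w=w-\beta(v)X_\kappa$. As $\beta$ is closed, the flow \eqref{free} acts on $\tilde w$ by $D\Gamma(\xi,t)$. By tameness,
\[
\|\tilde w\|=\sup_{t\in\R}e^{-|t|/4}\,|D\Gamma(\xi,t)\tilde w|
\]
is a continuous norm, and \eqref{free} multiplies it by at most $e^{|t|/4}$. Define cones of nonzero vectors by
\[
\cC^u:\ |v^0|+|v^-|+\|\tilde w\|\le\delta|v^+|,\qquad
\cC^s:\ |v^0|+|v^+|+\|\tilde w\|\le\delta|v^-| .
\]
When $P=0$, the following conditions hold:
\begin{itemize}
\item $D\Phi_1$ maps $\cC^u$ into its interior and more than doubles $|v^+|$ there;
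\item $D\Phi_{-1}$ does the same with $\cC^s$ and $|v^-|$.
\end{itemize}
Adding one term $\varepsilon_mP_m$ changes the maps $\Phi_t$, $|t|\le1$, only on a compact set. We choose $\varepsilon_m$ so small that these maps move by less than $2^{-m}$, that the cone conditions persist, and that the partial sums satisfy $|P|<\rho/2$ and $|X_{q_i}|<1/2$. Since the metric is complete and the sum is locally finite, near each point the maps $\Phi_t$, $|t|\le 1$, are eventually independent of $m$. Hence the final flow is complete and satisfies the same conditions.

For an invariant open set $Y'$ put
\[
\cW^u(Y')=\bigcup_{t\in\R}\Phi_t(W^u_0\times Y'),\qquad
\cW^s(Y')=\bigcup_{t\in\R}\Phi_t(W^s_0\times Y').
\]
These are open subsets of the immersed hypersurfaces $\cW^u=\cW^u(Y)$ and $\cW^s=\cW^s(Y)$, which we endow with their intrinsic topologies. Far in the past of any of its points, $\cW^u$ is unaffected by $P$ and has tangent space $\{v^-=0\}$. The cone conditions therefore give:
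\begin{itemize}
\item[(a)] every point of $\cW^u$ lies on an arc in $\cW^u$ tangent to $\cC^u$;
\item[(b)] $\cW^u$ is transverse to $\cC^s$.
\end{itemize}
Any arc tangent to $\cC^u$ is stretched until it meets $\Delta^s\times Y\subset\cW^s$. The symmetric statements hold for reversed time. Thus $\cW^u$ is dense and, by (a), so is $\cW^u\cap\cW^s$.

\step4 \emph{Moving in $Y$.} Fix an invariant open set $Z$, and an open subset $O$ of $\cW^u$ contained in $M\times Z$. Let $G$ be the set of endpoints of the forward orbit segments which start in $O$ and stay in $M\times Z$. It is open in $\cW^u$. By (b), the set
\[
A_i^\circ=\{y: G\text{ meets }W^s_i\times\{y\}\}\subset Z
\]
is open. Let $A_i$ be its closure. If $\ell_i$ is the length of $\gamma_i$ and $p_i=\int_{\gamma_i}\beta$, then $\Phi_{\ell_i}$ acts on the second factor of $W^s_i\times Y$ by $\sigma_i=\psi_{\ell_i}\chi_{p_i}$. Hence $\sigma_i(A_i)\subset A_i$.

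\smallskip
\emph{Claim 1. If $y\in A_i$, then $W^u_i\times\{y\}$ is a $C^1$ limit of arcs in $G$.}

We may assume that $y\in A_i^\circ$ is recurrent for $\sigma_i$, since such points are dense in $A_i$. By (a), some arc in $G$ tangent to $\cC^u$ passes through a point $(\xi,y)$ with $\xi\in W^s_i$. For large $m$, take the subarc around this point whose image under $\Phi_{m\ell_i}$ has the same unstable extent as $W^u_i$. Up to time $m\ell_i$ it stays close to $\gamma_i\times Y$, so it moves by \eqref{free} and remains in $G$. Along its image,
\[
|v^0|+|v^-|+\|\tilde w\|\le\delta e^{-3m\ell_i/4}|v^+| .
\]
This image contains $(g_{m\ell_i}\xi,\sigma_i^my)$, which tends to $(o_i,y)$ along a subsequence. Since $\beta=0$ near $o_i$, the claim follows.

\smallskip
\emph{Claim 2. Let $\eta$ be one of the chosen geodesics, from $\gamma_i$ to $\gamma_j$, and write $\Phi_t(\eta(0),y)=(\eta(t),y_t)$. If $y\in A_i$ and $y_t\in Z$ for $0\le t\le L$, then $y_L\in A_j$.}

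The arc $\Phi_L(W^u_i\times\{y\})$ is tangent to $\cC^u$. At $(\eta(L),y_L)$ it is therefore transverse to the product of $Y$ with the local weak stable manifold of $o_j$. By Claim 1, $G$ meets this hypersurface arbitrarily near that point. A small change of the arrival time brings the intersection point into $W^s_j\times Y$. This proves the claim.

\smallskip
\emph{Claim 3. $A_0$ is invariant under $\psi_s\chi_p$ for every $s\in\R$ and every period $p$ of $\beta$.}

The pairs $(s,p)$ such that $\psi_s\chi_p(A_0)\subset A_0$ form a closed semigroup. It is a group, by recurrence, because $A_0$ is the closure of an open set. It contains $(\ell_0,p_0)$. For $i\ge1$, the two free geodesics give, by Claim 2, maps $\Gamma^+,\Gamma^-$ of the form $\psi_s\chi_p$ with $\Gamma^+A_0\subset A_i$ and $\Gamma^-A_i\subset A_0$. Both $\Gamma^-\Gamma^+$ and $\Gamma^-\sigma_i\Gamma^+$ then preserve $A_0$, so the group contains $(\ell_i,p_i)$. Reversing a geodesic changes the sign of $p_i$. The group thus contains $(2,0)$ and $(2\sqrt2,0)$, hence $\R\times\{0\}$. As the $p_i$ generate the periods, the claim follows.

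\smallskip
\emph{Claim 4. $A_0$ is open and closed in $Z^\circ=\{y:\dist(y,Y\smallsetminus Z)>1\}$.}

Let $y\in A_0\cap Z^\circ$. Then $\phi^i_s(y)\in Z$ for $s\in[-\sqrt2,1]$. In \eqref{kick}, the map $\Gamma(\eta_\nu(0),L)$ is of the kind covered by Claim 3, because both ends of the segment lie in a ball where $\beta=0$. By Claims 2 and 3, if $\phi_s^i(y)\in A_0$ and $s,s+\lambda\in[-\sqrt2,1]$, then $\phi^i_{s+\lambda}(y)\in A_0$. Start at $s=0$; add $1$ whenever $s\le0$, and subtract $\sqrt2$ whenever $s>0$. This is an irrational rotation of $(-\sqrt2,1]$, so $\phi^i_s(y)\in A_0$ for all $s$ in that interval. The fields $X_{q_i}$ span $TY$, so composing their flows for small times fills a neighbourhood of $y$. This proves the claim.

\step5 \emph{Conclusion.} Any nonempty open subset of $M\times Y$ contains a nonempty open piece $O$ of $\cW^u$. Take $Z=Y$. Then $A_0\neq\emptyset$ by Step 3, so $A_0=Y$ by Claim 4. By Claim 1, the forward orbit of $O$ accumulates on all of $W^u_0\times Y$. Any other nonempty open set has a backward image which meets $W^u_0\times Y$, so it meets the forward orbit of $O$. Baire's theorem gives a dense forward orbit.

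Now consider a nest, and put $Y_0=Z_0=Y$. We have:
\begin{itemize}
\item[$(*)$] Let $x\in\cW^u\cap\cW^s(Y_k)$ have its orbit in $M\times Z_k$ for $t\ge t_k$. Then there are points of $\cW^u\cap\cW^s(Y_{k+1})$ with the same property, arbitrarily close to $x$ in $\cW^u$.
\end{itemize}
Indeed, apply Step 4 with $Z=Z_k$ and with $O$ a small neighbourhood of $\Phi_{t_k}x$. The set $A_0$ meets $Y_k$, so it contains $Y_k$ by Claim 4. Hence $G$ meets $W^s_0\times Y_{k+1}$, and from then on the orbit stays in $M\times Y_{k+1}$. The time reversal of $(*)$ is proved in the same way.

Given two nests $(Y^\pm_k,Z^\pm_k)$, start with any $x_0\in\cW^u\cap\cW^s$ and $t_0=0$. We construct points $x_k\in\cW^u(Y_k^-)\cap\cW^s(Y_k^+)$ and increasing times $t_k$ such that
\[
\Phi_t(x_k)\in M\times Z^\pm_j\qquad\text{whenever }\pm t\ge t_j\text{ and }j\le k .
\]
A small displacement inside $\cW^u$ preserves the conditions on the past, and those on any bounded time interval. So we may apply $(*)$ to $x_k$, then its time reversal, to obtain $x_{k+1}$ as close to $x_k$ as we wish. We then take $t_{k+1}$ so large that the orbit of $x_{k+1}$ lies in $M\times Y^\pm_{k+1}$ for $\pm t\ge t_{k+1}$. The $x_k$ can be made to converge to a point arbitrarily near $x_0$, whose orbit follows both nests.
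\end{proof}

\section{Proof of Theorem \ref{main}}

We first build the tubes, by iterating Proposition~\ref{step} below. Formulas are written for one ordering of the factors of $\A^3$, and apply to all three choices of the last factor. An \emph{axis} is a set $\{(0,0)\}\times\A\subset D\times D'\times\A$, where $D$ and $D'$ are periodic discs.

\begin{defin}
A \emph{network} consists of a closed $F$-invariant symplectic surface with boundary $S\subset\A^3$, an $F$-invariant function $\kappa>0$ on $S$, and a symplectic embedding $\Theta$ into $\A^3$ of a neighbourhood of
\[
\cN=\{(z,c)\in\R^4\times S:|z|^2\le\kappa(c)\},
\]
with $S$ slightly extended across its boundary. We require that $\Theta(0,c)=c$, that $F\Theta(z,c)=\Theta(z,Fc)$, and that the \emph{tube} $\Theta(\cN)$ meet no axis. We also require $S$ to be a finite union of pieces of two kinds.
\begin{itemize}
\item A \emph{corridor} is a surface $\{w\}\times\A\subset D\times D'\times\A$ with finitely many round holes, each compactly contained in a periodic disc. On it $\kappa$ is constant and $\Theta(z,(w,x))=(w+z,x)\in D\times D'\times\A$.
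\item A \emph{junction} is a compact piece over which the tube lies in one block.
\end{itemize}
A \emph{port} is the boundary of a hole, when this circle is a boundary component of $S$.
\end{defin}

\begin{lemma}\label{conn}
The complement of the tube in any block $B$ is connected.
\end{lemma}

\begin{proof}
Multiply the radial vector field $z\,\partial_z$ by a cutoff equal to $1$ on $\cN$ and supported very near $\cN$, and transport it by $\Theta$. Its flow preserves $B$. Under this flow no point enters the tube, and every point of the tube outside $S$ leaves it. Join two points outside the tube by a path in $B$ which avoids the surface $S$, and push this path by the flow for a long time. Together with the trajectories of its endpoints, the resulting path joins the two points outside the tube.
\end{proof}

\begin{prop}\label{step}
Consider a network, possibly empty, with at most one port in each block. Fix periodic discs $D,D'$, finitely many blocks $B\subset D\times D'\times\A$ in distinct $F$-orbits, and a nonempty open set $O_B$ in each of them. The network can be enlarged by the $F$-orbits of one corridor in $D\times D'\times\A$ and of some junctions, so that the following holds for each $B$.
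\begin{itemize}
\item[(a)] The new corridor carries a port in $B$, and this is the only port in $B$.
\item[(b)] If $B$ contained a port before, a junction in $B$ connects it to the new corridor, and the enlarged tube meets $O_B$.
\item[(c)] This junction is an annulus attached along the old port, together with a band. On it $\kappa$ is constant, except on the half of the annulus adjacent to the old port, where $\kappa$ is constant on concentric circles.
\end{itemize}
\end{prop}

\begin{proof}
The old tube misses the axis of $D\times D'\times\A$. It is the union of a compact set and of finitely many products of a closed ball with a closed subset of $\A$. Hence it also misses $\Pi=\{w\}\times\A$ for all small $w$. Take $w$ with both components nonzero, so that $\Pi$ meets no axis. In each $B$ make a hole in $\Pi$, which will give the new port. If $B$ has an old port, make a second hole. These operations, and those below, are repeated along $F$-orbits. This is consistent because the return maps to $B$ and to $D\times D'$ are the identity.

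Suppose that $B$ has an old port. Removing $\Pi$ and the axes, which have codimension four, leaves the set of Lemma~\ref{conn} connected. So there is an embedded arc in $B$ which starts at the old port along a radius of its hole, and ends along a radius of the second hole of $\Pi$, at the boundary of that hole. Apart from its initial point and its final radial segment, it avoids the old tube, $\Pi$ and the axes. If the old tube misses $O_B$, we make the arc pass through $O_B$.

Near each end of the arc we have product coordinates in $\R^4\times\R^2$, given by $\Theta$ at one end and by the formula for a corridor at the other. The arc is isotropic. Since $\mathrm{Sp}(4,\R)$ is connected, the framings of its symplectic normal bundle given near the ends extend along it. The isotropic neighbourhood theorem \cite{W} then gives a symplectic embedding of a neighbourhood of $\{0\}\times([0,1]\times\{0\})\subset\R^4\times\R^2$ along the arc. It can be taken to agree with the given coordinates near the ends, because Moser's argument changes nothing where the map is already symplectic.

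We have now extended $\Theta$ to a local symplectomorphism near the union of $\cN$, the zero sections over the new corridors, and the arcs. It is injective on this union, which is compact apart from finitely many product ends. Hence it is injective on a neighbourhood, uniform along those ends. We may assume that the image of this neighbourhood meets no axis.

Add to $S$ the new corridors, a thin annulus inside the hole of each old port concerned, and a narrow band along each arc, and round the corners. Let $\kappa$ be a small constant on the new parts, except on the outer halves of the annuli, where it interpolates radially between this constant and its old value. If the annuli, the bands and the constant are small enough, the new set $\cN$ lies in the neighbourhood where $\Theta$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]

\step1 \emph{The infinite network.} Enumerate the orbits of blocks. Apply Proposition~\ref{step} repeatedly, using every pair $D,D'$, in each of the three directions, infinitely often. At step $m$, use at least one block, and include a representative of each of the first $m$ orbits of blocks which meets $D\times D'\times\A$. Every block then receives infinitely many junctions. We let the sets $O_B$ used for these junctions run through a basis of open sets of $B$.

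Let $S_m$ be the surface obtained at step $m$, and let $S$ be the increasing union of the interiors of the $S_m$, regarded as an abstract surface. We get an equivariant symplectic embedding $\Theta$ of $\{|z|^2<\kappa(c)\}\subset\R^4\times S$, with dense image in $\A^3$.

Every port is eventually covered by a junction. Each of the other boundary circles of $S_m$ lies in a block. Along each of them choose, equivariantly, a thin half-open annulus in $S$ foliated by circles. These annuli, together with the half-annuli of Proposition~\ref{step}(c), will be called \emph{collars}. We take them pairwise disjoint.

Call a function on $S$ \emph{admissible} if it is $F$-invariant, is constant on each circle of each collar, and has zero differential outside the collars. Admissible functions Poisson commute, their flows are complete, and $\kappa$ is admissible. By Lemma~\ref{scale}, the map $J=\Theta\circ\cE$ embeds $\{|\zeta|<b\kappa(c)\}$ equivariantly onto an open dense subset of $\A^3$.

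\step2 \emph{Switching on the geodesic flow.} Choose admissible functions $k_m\ge0$ such that each point of $S$ has $k_m>0$ for all large $m$, and such that the support of $k_m$ is a closed subset of some $S_{m'}$ disjoint from its boundary. Choose $b_m\uparrow b$ and smooth even functions $\mu_m$ which have negative derivative on $(0,b_m)$ and vanish on $[b_m,\infty)$. Transported by $J$ and extended by zero, the function $\mu_m(I/\kappa(c))\,k_m(c)$ is smooth and $F$-invariant on $\A^3$. It has bounded derivatives, since it is independent of $c$ far along the corridors.

For $\delta_m>0$ decreasing fast enough, the sum
\[
K(I,c)=\sum_m\delta_m\,\mu_m\big(I/\kappa(c)\big)\,k_m(c)
\]
thus defines an arbitrarily $C^\infty$-small function on $X$, flat outside the image of $J$ times $\A^{n-3}$. For fixed $c$, it is a decreasing diffeomorphism from $(0,b\kappa(c))$ onto $(0,K(0,c))$.

Let $Y$ be the quotient of
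\[
\{(c,x,t,E)\in S\times\A^{n-3}\times\R\times\R:\ -K(0,c)<E<0\}
\]
by $(c,x,t+1,E)\sim(T_1(c,x),t,E)$. Give it the sum $\omega_Y$ of the symplectic form of $S\times\A^{n-3}$ and $dt\wedge dE$. Define $\rho$ on $Y$ by $K(\rho,c)=-E$. Then $\partial_E\rho>0$, and $\rho$ commutes with $\kappa$.

Before taking the quotient, the flows of $\rho$ and $\kappa$ fix $x$ and $E$, rotate the circles of the collars, and translate $t$. The speeds are constant along orbits, so the derivatives grow at most linearly. To bring $t$ back to $[0,1]$ one applies a number of iterates of $T_1$ which is also at most linear in time. On corridors $F$ acts through one of the tame maps $F_j$, on junctions it is periodic, and the $\tau_j$ are tame. Hence the two flows form a tame family.

\step3 \emph{Nests.} Consider the sets $\cV=\{a(z_j)\in I_j\text{ for all }j\}\subset X$, where each $I_j$ is a bounded open interval with endpoints in $\cQ$ or, if $\A=\R^2$, possibly an interval $[0,q)$ with $q\in\cQ$. They are $T_1$-invariant. Each block is either contained in the projection of $\cV$ to $\A^3$, in which case we call it a block of $\cV$, or disjoint from that projection. Let $Y(\cV)$ be the invariant open subset of $Y$ where $(c,x)\in\cV$.

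\smallskip
\emph{For any $m$, all the ports created after step $m$ in blocks of $\cV$ lie under a single connected component $Y(\cV,m)$ of $Y(\cV)\cap\{c\notin S_m\}$.}

\smallskip
Indeed, two successive such ports in the same block are connected inside that block, through the junction and the later corridor. If two blocks of $\cV$ differ in only one disc, some late corridor has a port in each, and its part lying in $\cV$ is connected. Any two blocks of $\cV$ are related by at most three such changes. Finally, the part of $Y(\cV)$ over a connected subset of $S$ is connected. This proves the assertion. The same argument with $\cV=X$ shows that $Y$ is connected, since every corridor carries a port when it is created.

Enumerate the countably many pairs $(\cV,\cV')$ with $\overline\cV\subset\cV'$. For the $i$-th pair, let $C_i\subset Y(\cV')$ be the closed set where $(c,x)\in\overline\cV$ and $c\notin\operatorname{int}S_i$. The family $(C_i)$ is locally finite. Choose functions $\phi_i$ with locally finite supports, equal to $2$ on $C_i$ and to $0$ outside $Y(\cV')$. Add $\sum d\phi_i^2$ to any complete metric on $Y$. For the resulting metric, $\dist(C_i,Y\smallsetminus Y(\cV'))\ge2$.

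Now let $\ba\in\cK^n$. By the choice of $\cQ$, there are sets $\cV_k$ with $\overline{\cV_{k+1}}\subset\cV_k$ and $\bigcap\cV_k=\cT_\ba$. Take increasing integers $m_k$, with $m_k$ at least the index of the pair $(\cV_{k+1},\cV_k)$. Then
\[
Y_k=Y(\cV_{k+1},m_k),\qquad Z_k=Y(\cV_k)
\]
form a nest. The metric does not depend on $\ba$, so one application of Proposition~\ref{transport} will serve for all the tori.

\step4 \emph{The diffeomorphism.} Let $\hat X$ be the quotient of $X\times\R$ by $(z,t+1)\sim(T_1z,t)$. A function $H$ on $\hat X$ defines the $2$-form $\omega+dH\wedge dt$, whose kernel is spanned by $\partial_t+X_H$. The return map of this suspension flow to $\{t=0\}$ is $T_1\circ\phi_H$, where $\phi_H$ is the Hamiltonian flow from time $0$ to time $1$.

Let $\Omega\subset\hat X$ be the open dense set of points $(J(I\xi,c),x,t)$ with $I>0$. Apply Proposition~\ref{transport} to $Y$. Require in addition that every partial sum of $P$ satisfy
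\[
\partial_E(\rho+P)>0,\qquad |P|<\tfrac12\min(\rho,\ b\kappa-\rho).
\]
Then
\[
j(\xi,y)=\big(J((\rho+P)\xi,\,c),\ x,\ t\big)
\]
is a diffeomorphism from $M\times Y$ onto $\Omega$, both for the partial sums and for $P$ itself. Define $H$ by $H\circ j=-E$ on $\Omega$, and by $H=K$ elsewhere.

For $P=0$ this gives $H=K$. Adding $\varepsilon_mP_m$ changes $H$ only on a compact subset of $\Omega$, by an amount which tends to $0$ in $C^\infty$ with $\varepsilon_m$. The bound on $|P|$ ensures that near each point of $\Omega$ only finitely many changes occur. If the $\varepsilon_m$ decrease fast enough, the final $H$ is therefore smooth and arbitrarily small on $X\times[0,1]$, and $H-K$ is flat outside $\Omega$. In particular the suspension flow preserves the complement of $\Omega$, hence also $\Omega$.

By Lemma~\ref{scale}, $j^*(\omega+dH\wedge dt)=\omega_P$. By \eqref{field}, $t$ increases along $\Phi$ at the rate $\partial_E(\rho+P)>0$. Both flows are complete, so $j$ maps the orbits of $\Phi$ onto the full oriented orbits of the suspension flow in $\Omega$. Set
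\[
T=T_1\circ\phi_H=T_0\circ\Psi,\qquad
\Psi=(\varphi_1\times\varphi_2\times\varphi_3\times\Id)\circ\phi_H .
\]
The map $\Psi$ is as close to $\Id$ as we wish. Every point of the tube has two coordinates in periodic discs. Hence $H$ is flat along $\cT_\ba$ for $\ba\in\cK^n$, and $\Psi$ is $C^\infty$-tangent to $\Id$ there.

Since $\Omega$ is dense, a dense orbit of $\Phi$ gives a dense orbit of $T$. This proves (i).

For (ii), observe that $j$ maps $M\times Y(\cV)$ into the suspension of $\cV$. Indeed, $J$ keeps a point in the block of $c$ if there is one; otherwise it changes only two coordinates, inside their periodic discs. An orbit of $\Phi$ which follows the nest of $\ba$ in the past and that of $\bb$ in the future therefore gives an orbit of $T$ heteroclinic from $\cT_\ba$ to $\cT_\bb$. Such orbits are dense by Proposition~\ref{transport}.
\end{proof}

\appendix
\section{Tame maps with dense periodic discs}\label{app}

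We prove Lemma~\ref{discs}. We use the following consequence of \cite{Sc}: on a compact invariant set, derivatives grow subexponentially if and only if all Lyapunov exponents of all ergodic measures vanish.

Let $F$ now denote an area-preserving map of $\A$. An \emph{integrable annulus} is an open annulus $A$ such that, for some $m$, the sets $A,\dots,F^{m-1}(A)$ are disjoint and
\[
F^m(x,y)=(x+h'(y),\,y)
\]
in symplectic coordinates $(x,y)\in\R/\mathbb Z\times(y_-,y_+)$ on $A$. A \emph{tiling} is an invariant family of pairwise disjoint periodic discs and integrable annuli with dense union. The components of $\{a\notin\cK\cup\cQ\}$ form a tiling for $\tau_j$.

\begin{lemma}\label{island}
Let $F$ be tame, and let an open set $O$ meet an annulus $A$ of a tiling. There is $\varphi$, compactly supported in $A$ and arbitrarily $C^\infty$-close to $\Id$, such that $F\circ\varphi$ is tame and has a tiling which contains all the old discs and a disc meeting $O$.
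\end{lemma}

\begin{proof}
After a small compactly supported change of $h$, there is a point $(0,y_0)\in O$ with $h'(y_0)=p/q$ in lowest terms and $h''(y_0)\ne0$. On a thin annulus $A'$ around $y=y_0$, write
\[
h(y)-h(y_0)-\tfrac pq(y-y_0)=\pm\tfrac12\eta(y)^2
\]
with $\eta'>0$. Near $x=0$, the functions $\xi=x/\eta'(y)$ and $\eta$ are symplectic coordinates.

Let $v(\xi)$ be an even function with small support, equal to $\xi^2/2$ near $0$. Choose it with two positive maxima, with no other critical points in the interior of its support apart from $0$, and with $v''=0$ at the maxima. Let $w(\eta)$ be a cutoff with small support, equal to $1$ near $0$. For a large integer $N$, put
\[
G=\pm\Big(\tfrac12\eta^2+\big(\tfrac{2\pi}N\big)^2v(\xi)\,w(\eta)\Big),
\]
where the second term is extended $1/q$-periodically in $x$. Replace the return map on $A'$ by the time-one map of $G$ composed with the rotation by $p/q$. These two maps commute. The change is compactly supported in $A'$ and tends to $0$ as $N\to\infty$.

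For large $N$, the critical points of $G$ lie on $\eta=0$, and the Hessian determinant is nonnegative at each of them. So the flow of $G$ has no hyperbolic equilibrium. An ergodic measure which is not carried by an equilibrium has exponent zero along the flow, hence both of its exponents vanish. Thus the new map is tame.

On a small open ellipse around $(0,y_0)$, bounded by a level curve of $G$, the flow is a rotation of period $N$. Every point of this ellipse other than its centre lies in arbitrarily small periodic discs. Fill the orbit of the ellipse with a maximal disjoint invariant family of such discs, one of which meets $O$.

The function $G$ has finitely many critical values, and its critical levels are nowhere dense. Every regular level circle has arbitrarily thin neighbourhoods which are integrable annuli, by the action-angle theorem and because the return map commutes with the flow of $G$. Fill the rest of the orbit of $A'$ with a maximal disjoint invariant family of such annuli. Together with the orbits of the components of $A\smallsetminus\overline{A'}$ and the other old tiles, this gives the required tiling.
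\end{proof}

Let $(O_m)$ be a basis of open sets of $\A$. Starting from $\tau_j$, apply Lemma~\ref{island} at step $m$ unless $O_m$ already meets a disc of the tiling. With small enough perturbations, the resulting maps $F^{(m)}$ converge to $F_j=\tau_j\circ\varphi_j$, with $\varphi_j$ arbitrarily close to $\Id$. Every $\tau_j^{-1}\circ F^{(m)}$ is the identity near $\{a\in\cK\cup\cQ\}$, which gives the tangency. A disc, once created, is never modified, so the discs of $F_j$ have dense union.

It remains to check tameness. Let $(Q_m)$ be an increasing exhaustion of $\A$ by compact sets bounded by circles with action in $\cQ$. They are invariant at every step. After step $m$ there is $n_m$ such that
\[
\sup_{Q_m}\big\|D(F^{(m)})^{\pm n_m}\big\|<e^{n_m/m}.
\]
Choose the later perturbations so small that this inequality also holds for $F_j$. By submultiplicativity, the exponential growth rate of the derivatives of $F_j$ on $Q_k$ is at most $1/m$ for every $m\ge k$. Hence $F_j$ is tame. \qed

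\begin{thebibliography}{CHPZ}
\bibitem[AK]{AK} D. Anosov, A. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. 23 (1970).
\bibitem[Be]{Be} G. Beiner, \emph{Infinite ECH capacities and Anosov flows}, arXiv:2606.28316.
\bibitem[Br]{Br} M. Brin, \emph{Topological transitivity of one class of dynamic systems and flows of frames on manifolds of negative curvature}, Funct. Anal. Appl. 9 (1975).
\bibitem[CHPZ]{CHPZ} J. Chen, H. Hu, Y. Pesin, K. Zhang, \emph{The essential coexistence phenomenon in Hamiltonian dynamics}, arXiv:1901.07713.
\bibitem[D]{D} R. Douady, \emph{Stabilit\'e ou instabilit\'e des points fixes elliptiques}, Ann. Sci. \'Ec. Norm. Sup\'er. 21 (1988).
\bibitem[F]{F} B. Fayad, \emph{Lyapunov unstable elliptic equilibria}, J. Amer. Math. Soc. 36 (2023).
\bibitem[FMS]{FMS} B. Fayad, J.-P. Marco, D. Sauzin, \emph{Attracted by an elliptic fixed point}, arXiv:1712.03001.
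\bibitem[FPSS]{FPSS} B. Fayad, J. Paradela, M. Saprykina, T. M.-Seara, \emph{On the density of Lyapunov unstable elliptic equilibria}, arXiv:2609.03722.
\bibitem[FS]{FS} B. Fayad, M. Saprykina, \emph{Topological weak mixing and diffusion at all times for a class of Hamiltonian systems}, arXiv:2104.05640.
\bibitem[GLS]{GLS} M. Gidea, R. de la Llave, T. M.-Seara, \emph{A general mechanism of diffusion in Hamiltonian systems: qualitative results}, Comm. Pure Appl. Math. 73 (2020).
\bibitem[Gi]{Gi} A. Givental, \emph{Lagrangian imbeddings of surfaces and unfolded Whitney umbrella}, Funct. Anal. Appl. 20 (1986).
\bibitem[GK]{GK} M. Guardia, V. Kaloshin, \emph{Orbits of nearly integrable systems accumulating to KAM tori}, arXiv:1412.7088.
\bibitem[H]{H} M. Herman, \emph{Some open problems in dynamical systems}, Doc. Math., Extra Vol. ICM II (1998), 797--808.
\bibitem[HPT]{HPT} H. Hu, Y. Pesin, A. Talitskaya, \emph{A volume preserving diffeomorphism with essential coexistence of zero and nonzero Lyapunov exponents}, Comm. Math. Phys. 319 (2013).
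\bibitem[KMV]{KMV} V. Kaloshin, J. Mather, E. Valdinoci, \emph{Instability of resonant totally elliptic points of symplectic maps in dimension 4}, Ast\'erisque 297 (2004), 79--116.
\bibitem[KS]{KS} V. Kaloshin, M. Saprykina, \emph{An example of a nearly integrable Hamiltonian system with a trajectory dense in a set of maximal Hausdorff dimension}, Comm. Math. Phys. 315 (2012), 643--697.
\bibitem[KZZ]{KZZ} V. Kaloshin, K. Zhang, Y. Zheng, \emph{Almost dense orbit on energy surface}, Proc. XVIth Int. Congress on Math. Physics, World Scientific, 2010.
\bibitem[MS]{MS} J.-P. Marco, D. Sauzin, \emph{Wandering domains and random walks in Gevrey near-integrable systems}, Ergodic Theory Dynam. Systems 24 (2004).
\bibitem[Mo]{Mo} R. Moeckel, \emph{Generic drift on Cantor sets of annuli}, Contemp. Math. 292 (2002).
\bibitem[NP]{NP} M. Nassiri, E. Pujals, \emph{Robust transitivity in Hamiltonian dynamics}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).
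\bibitem[P]{P} J. Paradela, \emph{Robustly transitive behavior in symplectic dynamics}, arXiv:2605.15922.
\bibitem[Sc]{Sc} S. Schreiber, \emph{On growth rates of subadditive functions for semiflows}, J. Differential Equations 148 (1998).
\bibitem[W]{W} A. Weinstein, \emph{Lectures on symplectic manifolds}, CBMS Regional Conf. Ser. 29, Amer. Math. Soc., 1977.
\bibitem[ZC]{ZC} J. Zhang, C.-Q. Cheng, \emph{Asymptotic trajectories of KAM torus}, arXiv:1312.2102.
\end{thebibliography}
\end{document}
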